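\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, geometry, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exe}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\scal}{sc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Invariant measures without full support]{Invariant probability measures without full support on the three-sphere}
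\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth volume-preserving flow on $S^3$ has an invariant probability measure whose support is a proper subset. Equivalently, no such flow is minimal, which is the smooth volume-preserving case of the Gottschalk conjecture. The result holds on every rational homology three-sphere admitting positive scalar curvature. On these manifolds it strengthens the non-unique ergodicity theorems of Taubes and Prasad and removes their hypotheses. The same method gives an almost existence theorem for periodic orbits, and the two results together prove a conjecture of Fish and Hofer.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study the supports of invariant measures of volume-preserving flows on a closed, connected, oriented three-manifold $M$. All flows and forms are of class $C^\infty$.

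\begin{defn}
A pair $(\lambda,\omega)$, consisting of a one-form and a closed two-form with $\lambda\wedge\omega>0$, is a \textbf{framed Hamiltonian structure}. Its \textbf{Hamiltonian vector field} $X$ is determined by $\lambda(X)=1$ and $\iota_X\omega=0$. If $\omega=d\nu$, the \textbf{self-linking number} is $\Lk(\omega)=\int_M\nu\wedge\omega$.
\end{defn}

\begin{exe}
A nowhere zero vector field $X$ preserving a volume form $\mathrm{vol}$ is the Hamiltonian vector field of $(\lambda,\iota_X\mathrm{vol})$, for any $\lambda$ with $\lambda(X)=1$.
\end{exe}

\begin{exe}\label{exe:levels}
A symplectic form on $I\times M$, where $I$ is an interval with coordinate $a$, can be written as $da\wedge\lambda_a+\omega_a$. For a suitable orientation of $M$, each $(\lambda_a,\omega_a)$ is a framed Hamiltonian structure. Its vector field $X_a$ directs the characteristics of $\{a\}\times M$.
\end{exe}

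A flow is \emph{minimal} if all of its orbits are dense. Every non-empty closed invariant set carries an invariant probability measure, so a flow is minimal exactly when all of these measures have full support. A uniquely ergodic volume-preserving flow is minimal. Ruling out minimality is therefore stronger than ruling out unique ergodicity.

Prasad \cite[Theorems 1.4 and 1.6]{P1} constructs invariant measures, in any odd dimension, from a proper pseudoholomorphic curve of finite $\omega$-energy in $\R\times M$. For exact $\omega$ he deduces that $X$ is not uniquely ergodic, provided that such a curve exists and that $\Lk(\omega)\neq0$. He leaves open when the measures fail to have full support. In dimension three, Taubes \cite{T2} had excluded unique ergodicity for exact $\omega$ with $\Lk(\omega)\ne0$; see also Ginzburg--Niche \cite{GN}.

The known obstructions to minimality need more structure. Fish and Hofer \cite{FH} treat energy levels in $\R^4$ and in certain symplectic cobordisms. Prasad \cite{P3} finds a dense union of proper closed invariant sets for energy levels in $\R^4$, $T^*S^2$ and $T^*T^2$. Cristofaro-Gardiner and Prasad \cite{CGP} do so for large classes of Reeb flows and area-preserving maps. An arbitrary volume-preserving flow on $S^3$ comes with no ambient manifold, contact form or cross-section of this kind. The Gottschalk conjecture asserts that $S^3$ has no minimal flow.\footnote{The preprint \cite{V} announces a proof. Later work, including \cite{FH}, treats the conjecture as open even for volume-preserving flows. We make no use of \cite{V}.}

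\subsection{Pseudoholomorphic curves in adapted cylinders}

\begin{defn}
A \textbf{$J$-curve} in an almost-Hermitian four-manifold is a closed, locally integer rectifiable two-current whose tangent planes are positively oriented complex lines.
\end{defn}

We often identify a curve with its support. We use three standard facts.
\begin{enumerate}
\item[(C1)] A $J$-curve is given by integration, with positive integer multiplicities, over a proper $J$-holomorphic map (\cite{DSS}; see \cite[Appendix B]{P1}).
\item[(C2)] A small ball of radius $s$ centered on a curve contains area at least $cs^2$. If $J_i\to J$ smoothly, then $J_i$-curves with locally bounded area have a subsequence converging to a $J$-curve, both as currents and locally in the Hausdorff sense. This is monotonicity together with Federer--Fleming compactness.
\item[(C3)] Two germs of non-constant $J$-holomorphic disks through a point either have the same image, or have an isolated intersection there, of positive index \cite{MW}.
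\end{enumerate}

Let $a$ be the $\R$-coordinate on $\R\times M$. A translation-invariant almost-complex structure $J$ is \textbf{adapted} if $J\partial_a=X$ and $J$ restricts to an $\omega$-compatible structure on $\xi=\ker\lambda$. The \textbf{$\omega$-energy} of a curve is the integral of $\omega$ over it.

We call $J$ \textbf{standard on a flow box} $B\subset M$ if $B$ has coordinates $(z=x+iy,t)$ in which $\lambda=dt$, $\omega=dx\wedge dy$ and $J\partial_x=\partial_y$. Then $z$ and $w=a+it$ are holomorphic coordinates on $\R\times B$. This can always be arranged by changing $\lambda$ and $J$, without changing $X$.

\subsection{Statement of main theorems}

\begin{thm}\label{thm:main}
Let $M$ be a rational homology three-sphere that admits a metric of positive scalar curvature. Then every volume-preserving flow on $M$ has an invariant probability measure whose support is not all of $M$.
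\end{thm}

The hypothesis holds for $S^3$ and for all connected sums of spherical space forms.

\begin{cor}
No smooth volume-preserving flow on $S^3$ is minimal or uniquely ergodic, whatever its self-linking number.
\end{cor}

\begin{thm}\label{thm:almost}
Let $M$ be as in Theorem \ref{thm:main}. For any symplectic form on $[-1,1]\times M$, almost every level $\{a\}\times M$ has a closed characteristic.
\end{thm}

For $M=S^3$, Theorems \ref{thm:almost} and \ref{thm:main} give the two parts of Conjecture 1 in the arXiv version of \cite{FH}. The main use of minimality is isolated in the next result, which assumes nothing about the genus or the index of the curves.

\begin{thm}\label{thm:barrier}
Let $M$ be a rational homology three-sphere with a framed Hamiltonian structure, and let $J$ be adapted and standard on a flow box. Suppose there are non-zero $J$-curves $C_i$ in $(-\infty,0)\times M$ such that
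\begin{itemize}
\item the area of $C_i$ in $(-1,0)\times M$ is bounded independently of $i$;
\item $a$ has a finite minimum $m_i$ on $C_i$, and $m_i\to-\infty$.
\end{itemize}
Then $X$ is not minimal.
\end{thm}

Replacing $(a,\lambda)$ by $(-a,-\lambda)$ and reversing the orientation of $M$ leaves $J$ unchanged. So the corresponding statement for maxima also holds.

\begin{rem}
Theorem \ref{thm:main} needs a hypothesis beyond homology: the horocycle flow on the Brieskorn homology sphere $\Sigma(2,3,7)$ is volume-preserving and minimal. We do not prove the Gottschalk conjecture for flows without a smooth invariant volume, since all of our area bounds come from $\omega$. The argument also relies on positivity of intersections, so unlike \cite{P1} it says nothing in higher dimensions.
\end{rem}

\subsection{Background and method}

We build a closed four-manifold with two long necks modeled on $\R\times M$. On it we count the solutions of the Seiberg--Witten equations that are nearly trivial beyond the necks. The count can change in a deformation only if a curve of controlled area runs down a neck and turns around, which Theorem \ref{thm:barrier} forbids for a minimal flow. The count is $1$ at the start of a certain deformation. At the end it is $0$, because a third neck, of positive scalar curvature, has appeared.

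Several ingredients come from earlier work. Intersecting a curve with its translates is the idea of Fish--Hofer \cite{FH}, and Lemmas \ref{lem:area} and \ref{lem:hbar} are versions of their area and energy estimates. Normalizing an end to obtain an invariant measure is the construction of \cite{P1}. The stretching used for Theorem \ref{thm:almost} follows \cite{FH2}. The passage from monopoles to curves is due to Taubes \cite{T1}; we prove the weak local form that we need using the Jacobians of \cite{PPS}. The count is modeled on Kronheimer--Mrowka \cite{KM1}, and the contradiction on the obstruction to taut foliations in \cite{KMOS}. Our handles are toric near-symplectic models as in \cite{GS}, deformed by Thurston's method as in \cite{ADK}.

\subsection{Roadmap}

Section \ref{sec:barrier} proves Theorem \ref{thm:barrier}. Section \ref{sec:sw} defines the count, and Section \ref{sec:deform} computes it in two ways. Section \ref{sec:proofs} proves Theorems \ref{thm:main} and \ref{thm:almost}. Appendix \ref{sec:jacobian} contains two estimates for Jacobians.

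\section{Proof of Theorem \ref{thm:barrier}}\label{sec:barrier}

\subsection{Area and energy}

Let $\varphi(a)$ be a function with small supremum norm. Put $\omega_\varphi=\omega+\varphi\,d\lambda$, and let $X_\varphi$ be the Hamiltonian vector field of $(\lambda,\omega_{\varphi(a)})$ on each level. Define $J_\varphi$ by $J_\varphi\partial_a=X_\varphi$ and $J_\varphi|_\xi=J|_\xi$. The forms $da\wedge\lambda$ and $\omega_\varphi$ are non-negative on $J_\varphi$-complex lines, and in this section area is measured by their sum. If $\varphi'>0$, then
$$\omega+d(\varphi\lambda)=\varphi'\,da\wedge\lambda+\omega_\varphi$$
is symplectic and compatible with $J_\varphi$.

\begin{lem}\label{lem:area}
Let $C$ be a $J_\varphi$-curve in $I\times M$. For a regular level $b$, put $\ell(b)=\int_{C\cap\{a=b\}}\lambda\geq0$. There is a constant $c_0$, independent of $C$ and $\varphi$, such that
$$\ell(b')\leq\Big(\ell(b)+c_0\int_C\omega_\varphi\Big)e^{c_0|b-b'|}.$$
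\end{lem}

\begin{proof}
The area between two levels equals the integral of $\ell$ plus the integral of $\omega_\varphi$. By Stokes' theorem, $|\ell(b')-\ell(b)|$ is at most $\sup|d\lambda|$ times this area. Apply Gronwall's inequality.
\end{proof}

So a bound on $\int_C\omega_\varphi$ and on the area in one slab bounds the area in every slab at bounded distance from it.

\begin{lem}\label{lem:vertical}
Let $T$ be a limit of positive multiples of $J$-curves in $I\times M$ whose masses are locally bounded and whose $\omega$-energies tend to zero. Then $T=\mu\,\partial_a\wedge X$ for a measure $\mu$ invariant under the local flows of $\partial_a$ and $X$. In particular, a non-zero $J$-curve of zero $\omega$-energy contains $I\times\gamma$ for a periodic orbit $\gamma$.
\end{lem}

\begin{proof}
The unit two-vector $\pi$ of a complex line satisfies $|\pi-\partial_a\wedge X|\leq C\omega(\pi)^{1/2}$. The Cauchy--Schwarz inequality then gives the form of $T$. Testing $\partial T=0$ on $h\lambda$ and on $h\,da$ gives $\int\partial_ah\,d\mu=\int Xh\,d\mu=0$ for every test function $h$. For the last assertion, the support contains $I\times\gamma$ for some orbit $\gamma$, which is periodic because area is locally finite.
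\end{proof}

\begin{lem}\label{lem:hbar}
There is $\hbar>0$ such that the following holds for all $\varphi$ sufficiently $C^\infty$-close to zero. If $a$ has minimum $0$ or maximum $0$ on a non-zero $J_\varphi$-curve $C$ in $(-1,1)\times M$, then $\int_C\omega_\varphi>\hbar$.
\end{lem}

\begin{proof}
Otherwise there are such curves with $\varphi_i\to0$ and energies tending to zero. Since $\ell$ vanishes on one side of $0$, their areas are bounded by Lemma \ref{lem:area}. A limit is a non-zero $J$-curve of zero $\omega$-energy that misses some level. This contradicts Lemma \ref{lem:vertical}.
\end{proof}

\subsection{Intersections}

\begin{lem}\label{lem:local}
Let $P_i$ and $E_i$ be holomorphic curves in an open subset of $\C^2$ with coordinates $(z,w)$. Suppose that
\begin{itemize}
\item $P_i\to P$, and near some point $P$ is a multiple of a graph over the $z$-axis;
\item $\int_{E_i}dx\wedge dy\to0$;
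\item $\ell_i^{-1}E_i\to\int[\{z\}\times\C]\,d\sigma(z)$ for some $\ell_i>0$ and a measure $\sigma$ of full support.
\end{itemize}
Then the number of points of $P_i\cap E_i$ tends to infinity.
\end{lem}

\begin{proof}
It suffices to show that each neighborhood of each point of the graph contains an intersection point for all large $i$. Suppose this fails along a subsequence. Subtract the graphing function from $w$, translate and rescale. We may then assume that $P=m\{w=0\}$ on $\{|z|<2,|w|<2\}$, and that $P_i\cap E_i$ is empty there. For large $i$, $P_i$ is the divisor of a Weierstrass polynomial $Q_i$, and $Q_i\to w^m$.

Choose a smooth subharmonic function $h\geq0$ on $\C\setminus\{0\}$ that vanishes outside the unit disk and equals $-\log|\cdot|$ plus a constant near $0$. Then $dd^ch$ extends to a smooth non-zero form $\tau\geq0$ on $\C$. Put
$$U_i(z)=\ell_i^{-1}\sum_{(z,w)\in E_i}h(Q_i(z,w)),$$
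with multiplicities. The function $h\circ Q_i$ is smooth along $E_i$ and vanishes for $|w|\geq3/2$. Stokes' theorem therefore gives
$$dd^cU_i=\ell_i^{-1}z_*(Q_i^*\tau|_{E_i}).$$
These are positive measures, and they converge to a positive multiple of $\sigma$.

On $\{|z|<3/2\}$, write $U_i=H_i-G_i$, with $H_i\geq0$ harmonic and $G_i\geq0$ the Green potential of $dd^cU_i$. The $G_i$ are bounded in $L^1$. The function $U_i$ vanishes off the projection of $E_i$, whose area tends to zero. Hence the unit disk contains a point where $H_i=G_i\leq C$. By Harnack's inequality, $0\leq U_i\leq H_i\leq C'$ on the unit disk. It follows that $U_i\to0$ in $L^1$ there. So $\sigma$ vanishes on the unit disk, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:barrier}]
Assume that $X$ is minimal. In particular it has no periodic orbit.

\emph{Step 1: no open piece of a curve is tangent to $\partial_a$.} Such a piece would lie in a leaf $I\times\gamma$. By (C3), the points of the leaf near which it is contained in the curve form an open and closed set. The curve would thus contain the whole leaf, which has infinite area in any slab.

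\emph{Step 2: two limits.} By the coarea formula, $C_i$ has a regular level in $(-1/2,0)$ of bounded length. Since $\omega$ is exact, the $\omega$-energy below this level is bounded. After translating upward by $1/2$ and restricting, we may assume that the $\omega$-energies of the $C_i$ are bounded.

The curve $C_i$ meets every level in $[m_i,0)$. Otherwise its part below an omitted level would be compact and would have zero $\omega$-energy, contrary to Lemma \ref{lem:vertical}.

Let $P_i$ be the translate of $C_i$ with minimum $0$. By Lemma \ref{lem:area} and (C2), we may assume that $C_i\to E$ in $(-\infty,0)\times M$ and $P_i\to P$ in $\R\times M$. Both limits have finite $\omega$-energy. The curve $E$ meets every negative level, and $P$ meets every positive level.

\emph{Step 3: the ends fill $M$.} Translate $E$ so that a sequence of levels tending to $-\infty$ is moved to $0$. Divide each translate by its area in $[-1,1]\times M$, which is bounded below by (C2). By Lemmas \ref{lem:area} and \ref{lem:vertical}, a subsequence converges to $\mu\,\partial_a\wedge X$ with $\mu$ non-zero and invariant. By minimality, $\mu$ has full support. Over the flow box $B$, the limit thus has the form required in Lemma \ref{lem:local}.

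The same argument applies to $P$ at $+\infty$, so $P$ meets $\R\times B$. By Step 1, it is a multiple of a graph over the $z$-axis near some point there.

\emph{Step 4: an upper bound.} For $s\in(0,1)$, let $E^s$ be the upward translate of $E$ by $s$, restricted to $\{a<0\}$. We claim that for all but countably many $s$, the curve $E^s$ shares no open piece with $E$ or with any $C_i$. By Step 1, every open piece of these curves contains one of a fixed countable collection of disks, each of which has pairwise disjoint small translates. As $E$ has locally finite area, each disk lies in $E^s$ for at most countably many $s$. This proves the claim. Fix such an $s$.

By (C3), the set $E\cap E^s$ is countable. Choose $b_0<b_1<0$ such that it misses $[b_0,b_1]\times M$. For large $i$, the part of $C_i$ in this slab lies in a fixed compact set disjoint from $E^s$.

Since $H^2(M;\R)=0$, the locally finite cycle $E^s$ is a boundary. So its complement carries a closed one-form $\vartheta$ whose integral around the boundary of a disk is the intersection number of that disk with $E^s$. Let $h(a)$ equal $1$ for $a\leq b_0$ and $0$ for $a\geq b_1$. The part of $C_i$ in $\{a\leq b_1\}$ is compact. Stokes' theorem for $h\vartheta$ and positivity of intersections give
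$$\#\big(C_i\cap E^s\cap\{a\leq b_0\}\big)\leq\Big|\int_{C_i}dh\wedge\vartheta\Big|.$$
The right side is bounded independently of $i$.

\emph{Step 5: a lower bound.} Let $E_i$ be the upward translate of $E^s$ by $-m_i$. Its $\omega$-energy on compact sets tends to zero. By Step 3, Lemma \ref{lem:local} applies to a subsequence of $P_i$ and $E_i$ in a bounded part of $\R\times B$. The number of intersection points there tends to infinity, contradicting Step 4.
\end{proof}

\section{A partial Seiberg--Witten count}\label{sec:sw}

\subsection{Backgrounds}

Let $Y$ be a closed, connected, oriented Riemannian four-manifold with a spin$^c$ structure and $b_2(Y)=0$. Denote Clifford multiplication by $\rho$, the scalar curvature by $\scal$, and its negative part by $\scal_-\geq0$. For a positive spinor $\psi$, define the real self-dual form $q(\psi)$ by $\langle q(\psi),\zeta\rangle=\langle i\rho(\zeta)\psi,\psi\rangle$. Then $|q(\psi)|=\sqrt2|\psi|^2$. For a connection $A$ on the determinant line, put $\Phi=\frac i2F_A$. This is an exact real form, and the Weitzenb\"ock formula reads
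\begin{equation}\label{eq:weitz}
\mathcal D_A^*\mathcal D_A=\nabla_A^*\nabla_A+\tfrac14\scal-i\rho(\Phi^+).
\end{equation}

On an open set $N$, a self-dual form $\Omega$ of length $\sqrt2$ determines an almost-complex structure $J$. The canonical spin$^c$ structure of $J$ has a unit spinor $\psi_0$ with $q(\psi_0)=\Omega$. There is a unique connection making $\psi_0$ harmonic, whether or not $\Omega$ is closed. Let $\kappa$ be its form $\Phi$.

Over $N$, the given spin$^c$ structure is the canonical one twisted by a line bundle. The connection $A$ induces a connection $D$ on this bundle, with real curvature $F=\Phi-\kappa$. Write $\psi=\alpha\psi_0+\beta$ with $\beta\perp\psi_0$, and set
\begin{equation}\label{eq:defs}
\begin{gathered}
\fe=|D\alpha|^2+2r(1-|\alpha|^2)^2,\qquad \fb=\operatorname{Im}(\bar\alpha D\alpha),\\
j=F+d\fb=(1-|\alpha|^2)F+iD\alpha\wedge\overline{D\alpha}.
\end{gathered}
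\end{equation}
Here $r$ is a large parameter.

\begin{defn}
A \textbf{background} consists of $Y$ as above, a two-form $\Omega$, a self-dual form $\fq$, an open set $N$, smooth functions $\chi,\chi_0,\chi_*:Y\to[0,1]$, and a one-form $\nu$ defined near $\supp\chi_0$, such that:
\begin{enumerate}
\item on $N$, the form $\Omega$ is self-dual of length $\sqrt2$, and $\fq=\kappa^+$;
\item $\supp(1-\chi)\subset N$ and $\chi\chi_*=0$;
\item $\chi_*=1$ near $\supp(1-\chi_0)$, and $\chi_0$ vanishes on some ball;
\item $d\nu=\Omega$.
\end{enumerate}
Its \textbf{cost} is
$$\int_Y(\chi^2\scal_-+|d\chi|^2)|\Omega|+\Big|\int_Yd(\chi^2)\wedge\nu\wedge\kappa\Big|.$$
A family of backgrounds is \textbf{tame} if two conditions hold. First, $\Omega$, $\fq$ and $\scal_-$ are bounded in $L^2$. Second, every sequence has a subsequence along which the sets $N$ are identified so that the metrics, $\Omega$, $\nu$ and the three functions converge smoothly on $N$, with $1-\chi$ supported in a fixed compact set.
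\end{defn}

Thus $\Omega$ may degenerate where $\chi=1$, and it may fail to be closed where $\chi_0=0$. Adding an exact form to $\nu$ does not change the cost.

A background is \textbf{$r$-admissible} if $\|\Omega^-\|_{L^2}\leq1/r$. On such a background we consider the equations
\begin{equation}\label{eq:sw}
\mathcal D_A\psi=0,\qquad\Phi^+=r(\Omega^+-q(\psi))+\fq+\fp.
\end{equation}
The self-dual form $\fp$ serves to achieve transversality. It satisfies $|\fp|\leq1/r$ and is supported in a fixed ball where $\chi_0=0$. Put $\cE=\int\chi_*\fe$.

\begin{prop}\label{prop:limit}
Fix a tame family with cost at most $K$, and let $e_0>0$ be sufficiently small. Consider solutions of \eqref{eq:sw} on $r$-admissible members of the family, with $r\to\infty$ and $\cE\leq3e_0$. Along a subsequence, the measures $\fe\,\mathrm{dvol}$ converge on $N$ to $2\pi\Omega|_C$, where $C$ is a curve for the limiting structure and
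\begin{equation}\label{eq:limit}
C\cap\supp(1-\chi_0)=\emptyset,\qquad2\pi\int_C(1-\chi^2)\Omega\leq K.
\end{equation}
\end{prop}

\begin{proof}
Unlabeled norms are $L^2$ norms, and $c$ denotes constants independent of $r$.

\emph{Step 1: an energy bound.} Put $u=\Omega^+-q(\psi)$. Apply \eqref{eq:weitz} to $\psi$ and pair with $h^2\psi$, for a function $h$. Since $\langle\Phi,q(\psi)\rangle=\langle\Phi,\Omega^+\rangle-r|u|^2-\langle\fq+\fp,u\rangle$, we get
$$\int h^2\langle\Phi,\Omega^+\rangle=\int|\nabla(h\psi)|^2+rh^2|u|^2+h^2\langle\fq+\fp,u\rangle+(\tfrac14h^2\scal-|dh|^2)|\psi|^2.$$
We have $|\psi|^2\leq|\Omega|+|u|$. So for $h=1$ and for $h=\chi$,
\begin{equation}\label{eq:basic}
\int|\nabla(h\psi)|^2+rh^2|u|^2\leq\int h^2\langle\Phi,\Omega^+\rangle+\int(h^2\scal_-+|dh|^2)|\Omega|+c\|u\|.
\end{equation}

Let $E=\|\nabla\psi\|^2+r\|u\|^2$. As $\Phi$ is exact, $\|\Phi\|^2=2\|\Phi^+\|^2\leq c(rE+1)$. The form $\Omega'=\Omega-d(\chi_0\nu)$ is supported where $\chi_*=1$, and
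$$\int\Omega\wedge\Phi=\int\Omega'\wedge(\kappa+j-d\fb).$$
Integrate the last term by parts, and use \eqref{eq:defs} and the bound on $\cE$. The result is at most $c+cr^{-1/2}\|\Phi\|$. Also $\int|\langle\Phi,\Omega^-\rangle|\leq\|\Phi\|/r$. So \eqref{eq:basic} with $h=1$ gives $E\leq c+c\sqrt E$. Hence $E\leq c$ and $\|\Phi\|^2\leq cr$.

\emph{Step 2: the limit.} On $N$,
\begin{equation}\label{eq:u}
|u|^2=2(1-|\alpha|^2)^2+4(1+|\alpha|^2)|\beta|^2+2|\beta|^4.
\end{equation}
Thus $\fe$, $r|\beta|^2$ and $j$ are locally bounded in $L^1$.

Apply \eqref{eq:weitz} to $\psi$ and pair with $h^2\beta$, where $h$ has compact support in $N$. The terms containing $r$ contribute $2rh^2(1+|\psi|^2)|\beta|^2$. Since $\psi_0$ is harmonic and orthogonal to $\beta$, the other terms involving $\alpha$ are $O(h^2(|D\alpha|+|\fp||\alpha|)|\beta|)$. For large $r$ it follows that
\begin{equation}\label{eq:beta}
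\int|\nabla(h\beta)|^2+rh^2(1+|\psi|^2)|\beta|^2\leq c\int r^{-1}h^2(|D\alpha|^2+|\fp|^2)+|dh|^2|\beta|^2.
\end{equation}
The right side is $O(1/r)$. The Dirac equation gives $|D^{0,1}\alpha|\leq c|\nabla\beta|$, so $D^{0,1}\alpha\to0$ locally in $L^2$. Up to terms of size $|\fp|\,|1-|\alpha|^2|$, the curvature equation gives
\begin{equation}\label{eq:trace}
\begin{aligned}
\langle j,\Omega\rangle&=\fe-2|D^{0,1}\alpha|^2+2r(1-|\alpha|^2)|\beta|^2,\\
|j^{0,2}|&\leq c\big(r\,|1-|\alpha|^2|\,|\alpha||\beta|+|D\alpha||D^{0,1}\alpha|\big).
\end{aligned}
\end{equation}
By \eqref{eq:beta} and the Cauchy--Schwarz inequality, both $\langle j,\Omega\rangle-\fe$ and $j^{0,2}$ tend to zero locally in $L^1$.

Let $C$ be a subsequential limit of the closed currents $j/2\pi$. It is integer rectifiable by Lemma \ref{lem:jacobian}(1). It has type $(1,1)$ and non-negative trace, so it is a $J$-curve, and $\fe\,\mathrm{dvol}\to2\pi\Omega|_C$. In particular $2\pi\int_C\chi_*\Omega\leq3e_0$. For small $e_0$, monotonicity gives the first part of \eqref{eq:limit}.

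\emph{Step 3: the area.} We have $\fb=-\frac12d|\alpha|^2\circ J+O(|\alpha||D^{0,1}\alpha|)$, which tends to zero as a distribution. Hence $F\to2\pi C$. By Stokes' theorem,
$$0=\int d(\chi_0\nu)\wedge\Phi=\int\chi^2\Omega\wedge\Phi+\int(1-\chi^2)\,d(\chi_0\nu)\wedge F+\int d(\chi^2)\wedge\nu\wedge\kappa.$$
The middle term tends to $2\pi\int_C(1-\chi^2)\Omega$. The first term differs from $\int\chi^2\langle\Phi,\Omega^+\rangle$ by $O(r^{-1/2})$. By \eqref{eq:basic}, it is at least $-\int(\chi^2\scal_-+|d\chi|^2)|\Omega|-o(1)$. This proves the second part of \eqref{eq:limit}.
\end{proof}

\subsection{The count}

\begin{defn}
A tame family with cost at most $K$ is \textbf{sealed} if, for each of its limiting structures on $N$, no curve satisfying \eqref{eq:limit} meets $\{\chi_*>0\}$.
\end{defn}

Fix a sealed family and a small $e_0$. By Proposition \ref{prop:limit}, for all large $r$,
\begin{equation}\label{eq:gap}
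\text{no solution on an $r$-admissible member has }e_0\leq\cE\leq3e_0.
\end{equation}
The gauge classes of solutions with $\cE<2e_0$ therefore form an open and closed subset $\mathcal M$ of the compact moduli space. It contains no reducible solution, since $\psi=0$ gives $\fe=2r$. For generic $\fp$, it is a closed manifold of the expected dimension $d$.

We will have $d=0$ or $d=2$. If $d=0$, let $n(Y)\in\mathbb Z/2$ be the number of points of $\mathcal M$. If $d=2$, we will be given two loops $\Gamma_\pm$ in $Y$. Then $n(Y)$ is the mod $2$ degree of the holonomy map
$$\mathcal M\to U(1)^2,\qquad[A,\psi]\mapsto\Big(\exp\int_{\Gamma_\pm}\tfrac12(A-A_{\mathrm{ref}})\Big),$$
where $A_{\mathrm{ref}}$ is any reference connection.

By \eqref{eq:gap} and the usual cobordism argument, $n$ is independent of $\fp$ and constant along paths of $r$-admissible members of the family. It is unchanged by homotopies of the loops. Its definition does not involve $\chi$ or $\nu$. We will use finitely many sealed families. The number $e_0$ is chosen after all of them, and $r$ is chosen last.

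\begin{lem}\label{lem:one}
Suppose that $N=Y$, that $\chi=0$, and that the spin$^c$ structure is the canonical one. Then $n(Y)=1$ for large $r$.
\end{lem}

\begin{proof}
The cost is zero. So the background is sealed, and $\int_Y\fe\to0$ as $r\to\infty$, uniformly over solutions with $\cE\leq3e_0$. Take $\fp=0$, and $h=1$ in \eqref{eq:beta}. Then \eqref{eq:trace} gives $\int\Omega\wedge j\geq\frac12\int\fe$, while \eqref{eq:u} gives $\|F\|^2=2r^2\|u\|^2\leq cr\int\fe$. By Lemma \ref{lem:jacobian}(2) and a partition of unity,
$$\tfrac12\int\fe\leq c\Big(r^{-1/4}+\big(\textstyle\int\fe\big)^{1/2}\Big)\int\fe.$$
So $\fe=0$ for large $r$, and $\beta=0$ by \eqref{eq:beta}. Thus $\mathcal M$ consists of the single solution $\alpha=1$, $\beta=0$, $D=d$.

The index is zero, so it remains to show that the linearization has no kernel modulo gauge. Represent a kernel element with $\dot\alpha$ real. The variation of $D\alpha$ is $\varpi=d\dot\alpha+i\vartheta$, for a real one-form $\vartheta$. The proof of \eqref{eq:beta}, applied to the linearized equations, gives $\|\varpi^{0,1}\|^2+\|\dot\beta\|^2\leq cr^{-1}\|\varpi\|^2$. The quadratic part of $j$ is $2d(\dot\alpha\vartheta)$. So the quadratic part of \eqref{eq:trace} gives
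$$\tfrac12\|\varpi\|^2+8r\|\dot\alpha\|^2\leq2\Big|\int d\Omega\wedge\dot\alpha\vartheta\Big|\leq c\|\dot\alpha\|\|\varpi\|.$$
For large $r$, the element vanishes.
\end{proof}

We quote the standard compactness and gluing theorem for necks of positive scalar curvature; see \cite{Fr}, \cite[Chapter 4]{Ni} and \cite{KM2}. On a rational homology sphere of positive scalar curvature, the only three-dimensional solution in a given spin$^c$ structure is a non-degenerate reducible, so no breaking occurs.

\begin{thm}\label{thm:gluing}
Let $Y_\infty$ be a connected spin$^c$ four-manifold with finitely many cylindrical ends, whose cross-sections are rational homology spheres of positive scalar curvature. Consider the Seiberg--Witten equations with a compactly supported perturbation. Form closed manifolds $Y_T$ by truncating the ends at length $T$, and then either gluing them in $k$ pairs or, with $k=0$, capping round ends with fixed balls of positive scalar curvature. Let $d$ be the expected dimension on $Y_T$.
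\begin{enumerate}
\item Consider a sequence of solutions on $Y_T$ with $T\to\infty$, or of finite energy solutions on $Y_\infty$. Modulo gauge, a subsequence converges smoothly on compact sets to a finite energy solution on $Y_\infty$.
\item After a generic small perturbation supported in a given ball, the irreducible finite energy solutions are regular and form a manifold of dimension $d-k$.
\item Suppose that the ends are round spheres and $d=k$. Each regular irreducible solution on $Y_\infty$ has a neighborhood in which, for large $T$, the solutions on $Y_T$ are regular and form a torus $U(1)^k$ of gluing parameters. On this torus, the holonomy map along loops dual to the $k$ necks has degree $\pm1$.
\end{enumerate}
\end{thm}

\section{Handles and necks}\label{sec:deform}

From now on $M$ is as in Theorem \ref{thm:main}.

\subsection{Closing up a symplectic cylinder}\label{subsec:closing}

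Let $Z=I\times M$, with $I$ compact, carry a symplectic form $\Omega=da\wedge\lambda_a+\omega_a$ and a compatible $J$. Regard $I$ as an arc of a circle, and put $Y_0=S^1\times M$. As $a$ runs through the rest of the circle, let the pair $(\lambda_a,\omega_a)$ retrace its path. This extends $\Omega$ to a non-degenerate form on $Y_0$, which need not be closed.

Near two points outside $Z$, make $\Omega$ constant in a chart and multiply it by a large positive function. In this way $Y_0$ becomes an almost-Hermitian manifold containing two flat round balls $B_\pm\subset\C^2$ of any prescribed radius. The construction can be made continuously in one-parameter families. Give $Y_0$ its canonical spin$^c$ structure.

We take $\chi_0$ and $1-\chi_*$ to be supported in the interior of $Z\sqcup B_+\sqcup B_-$, and equal to $1$ outside collars of the boundary. The collars of $B_\pm$ will never be modified. A curve satisfying \eqref{eq:limit} cannot meet them, since the squared radius would have a local maximum on it. So the sealing condition needs to be checked only near the two ends of $Z$.

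We adjust metrics as follows. A metric with a given volume form is determined by its bundle of self-dual forms, which can be any maximal positive subbundle for the wedge product. Given a metric and a two-form $\Omega$, put $x_\pm=|\Omega^\pm|$. For a function $m>x_+x_-$, replace the self-dual bundle by the graph of
\begin{equation}\label{eq:graph}
\zeta\mapsto m^{-1}\langle\zeta,\Omega^+\rangle\Omega^-.
\end{equation}
Nothing changes where $\Omega^-=0$. If $x_-<x_+$, the choice $m=x_+^2$ makes $\Omega$ self-dual.

\begin{lem}\label{lem:metric}
For each $\epsilon>0$ there is a choice of $m$, depending smoothly on the metric and on $\Omega$, such that in the new metric $|\Omega^-|^2\,\mathrm{dvol}\leq(\Omega\wedge\Omega)_-+\epsilon\,\mathrm{dvol}$.
\end{lem}

\begin{proof}
Take $m=\frac12(x_+^2+x_-^2)+\big(\frac14(x_+^2-x_-^2)^2+\epsilon^2\big)^{1/2}$. It exceeds $\max x_\pm^2$ by at most $\epsilon$. With $s=x_+x_-/m$, the new value of $|\Omega^-|^2$ is
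$$\frac{(x_--sx_+)^2}{1-s^2}=\frac{x_-^2(m-x_+^2)^2}{m^2-x_+^2x_-^2}\leq m-x_+^2.$$
Finally, $\Omega\wedge\Omega=(x_+^2-x_-^2)\,\mathrm{dvol}$.
\end{proof}

\subsection{Adding two handles}\label{subsec:handles}

On $\C^2\setminus\{0\}$, let $R$ be the radius and let $\theta_1,\theta_2$ be the arguments of $z,w$. Put $\nu_0=\frac12|z|^2d\theta_1+\frac12|w|^2d\theta_2$. For small $\varrho>0$, the map $\iota(z,w)=\varrho^2(z,\bar w)/R^2$ is an orientation-preserving conformal involution, and
$$\iota^*\nu_0=(\varrho/R)^4\big(\tfrac12|z|^2d\theta_1-\tfrac12|w|^2d\theta_2\big).$$
Let $\zeta(R)$ be a cutoff function equal to $1$ for $R\leq1/8$ and to $0$ for $R\geq1/4$. Define
$$\nu_\varrho=\zeta(R\circ\iota)\,\nu_0+\zeta(R)\,\iota^*\nu_0=p_1\,d\theta_1+p_2\,d\theta_2.$$
The \textbf{handle} is the set $\{R\leq\frac12,\ R\circ\iota\leq\frac12\}$ with the form $d\nu_\varrho$. Near each of its two boundary spheres it is standard, by means of the identity and of $\iota$ respectively.

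In the two cutoff shells, $d\nu_\varrho$ differs from the standard form by $O(\varrho^4)$. Between them it is a sum of two self-dual forms, whose lengths agree only at $R=\varrho$. Its restriction to that sphere is $2\,dx\wedge dy$, so it can vanish there only if $w=0$, and direct computation shows that it does. Thus $d\nu_\varrho$ is symplectic off the circle $\{w=0,R=\varrho\}$. It is self-dual once the conformal class is changed by $O(\varrho^4)$ in the cutoff shells, using \eqref{eq:graph}. Note also that
\begin{equation}\label{eq:axis}
p_1\geq\varrho^2\text{ on }\{w=0\},\text{ with equality on the zero circle.}
\end{equation}

Fix a small $\varrho_0$. Fix tubular neighborhoods $U'\Subset U$ of the zero circle on which $|p_1-\varrho_0^2|<\varrho_0^2/2$. On this handle, fix a metric in the above conformal class for which $d\nu_{\varrho_0}$ has length $\sqrt2$ outside $U'$, and a form $\fq$ equal to $\kappa^+$ outside $U'$.

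Suppose that $Z$ contains two balls, on opposite sides of a level $S_0$ and away from the collars. Suppose that on each of them the metric and $\Omega$ are $\delta$ times those of the standard ball of radius $1/2$. Take balls of the same kind at the centers of $B_\pm$. Join the upper ball of $Z$ to $B_+$, and the lower ball to $B_-$, by replacing each pair with a copy of the fixed handle, its metric and form multiplied by $\delta$. Call the result $Y$.

We have $b_2(Y)=0$, and the expected dimension is $2$. Let $\Gamma_\pm$ be loops that miss $S_0$, each passing once through the corresponding handle and not through the other. The set $Z\#B_+\#B_-$ has $b_1=b_2=0$, so the primitive $\nu$ exists and is unique up to exact forms.

\begin{prop}\label{prop:handles}
There are a universal constant $c_1$ and a tame family of cost at most $c_1\delta$ with the following properties. It contains $Y_0$ and $Y$. Its members agree with $Y_0$, and have $\chi=0$, outside the four balls. If it is sealed, then $n(Y)=1$ for large $r$.
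\end{prop}

\begin{proof}
We describe the family for $\delta=1$. Multiplying the metric and the form by $\delta$ multiplies the cost by $\delta$. Take a fixed $\chi$ that drops from $1$ to $0$ in the shells $1/3<R<1/2$. On the punctured ball, fix a conformally flat metric $g_{\mathrm{cyl}}$ that is Euclidean for $R\geq1/4$ and is $R^{-2}$ times Euclidean for $R\leq1/8$. For small $s>0$, put $\nu'=(1-\zeta(R/s))\nu_0$. Then $\|d\nu'-d\nu_0\|=O(s^2)$, and this norm is conformally invariant.

Start from $Y_0$. In each ball, change the metric conformally to a long truncation of $g_{\mathrm{cyl}}$, closed by a rotationally symmetric cap of positive scalar curvature. Interpolate linearly from $\nu_0$ to $\nu'$, and then lengthen the four cylinders indefinitely.

Next start from $Y$. In each handle, deform $\fq$ to zero and change the metric conformally, so that up to the $O(\varrho^4)$ correction it is $g_{\mathrm{cyl}}$ on $\{R\geq\varrho\}$ and $\iota^*g_{\mathrm{cyl}}$ on $\{R\leq\varrho\}$. Decrease $\varrho$ from $\varrho_0$ to $s/100$. Interpolate linearly from $\nu_\varrho$ to $\nu'+\iota^*\nu'$, and remove the correction to the metric. This creates an anti-self-dual part of norm $O(s^2)$. Then let $\varrho\to0$ with $s$ fixed.

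In all of these backgrounds, $\scal_-$ and $\fq$ are supported in regions of uniformly bounded geometry and volume, and $\|\Omega\|$ is bounded. So they form a tame family, with cost bounded independently of $s$. Given $r$, both paths are $r$-admissible for small $s$, and they converge to the same manifold $Y_\infty$ with four cylindrical ends.

By Theorem \ref{thm:gluing}(1) and (2), for generic $\fp$ there are finitely many solutions on $Y_\infty$ with $\cE\leq3e_0$. By Theorem \ref{thm:gluing}(3) and \eqref{eq:gap}, none has $\cE=2e_0$, and both $n(Y_0)$ and $n(Y)$ count those with $\cE<2e_0$. Lemma \ref{lem:one} finishes the proof.
\end{proof}

\subsection{Forms with zero self-linking number}

\begin{lem}\label{lem:coboundary}
Suppose that an open set $V\subset M$ meets every orbit of $X$. Then every smooth function has the form $Xf+h$, with $h$ compactly supported in $V$.
\end{lem}

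\begin{proof}
Let $\phi^t$ be the flow. By a partition of unity, it suffices to treat a function $v$ whose support is carried into $V$ by some $\phi^T$. Then $v=X\int_0^Tv\circ\phi^{-t}\,dt+v\circ\phi^{-T}$.
\end{proof}

For closed two-forms $\omega_0,\omega_1$ on $M$, put
$$\dist(\omega_0,\omega_1)=\inf\int_{[0,1]\times M}|\Psi\wedge\Psi|.$$
The infimum is over closed two-forms $\Psi$ equal to the pullback of $\omega_i$ near $\{i\}\times M$. This is a pseudometric, and it is homogeneous of degree two. Forms related by an isotopy have distance zero, since a two-form pulled back from $M$ has zero square. Linear interpolation gives
\begin{equation}\label{eq:linear}
\dist(\omega,\omega+d\vartheta)\leq2\int_M|\vartheta\wedge\omega|+\int_M|\vartheta\wedge d\vartheta|.
\end{equation}

We need the following known fact. \emph{A compactly supported Hamiltonian diffeomorphism of an open disk with zero Calabi invariant is generated by compactly supported Hamiltonians of arbitrarily small $L^1$ norm.} Indeed, the maps with this property form a normal subgroup of the kernel of the Calabi homomorphism. The subgroup is non-trivial by Eliashberg--Polterovich \cite{EP}, and the kernel is simple by Banyaga \cite{Ba}.

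\begin{lem}\label{lem:null}
If $\omega$ is closed and nowhere zero, and $\Lk(\omega)=0$, then $\dist(\omega,0)=0$.
\end{lem}

\begin{proof}
Let $X$ span $\ker\omega$. There are finitely many disjoint transverse disks whose interiors together meet every orbit \cite{Wi}. Join them by thin transverse bands, along arcs nowhere tangent to $X$, to get a single disk. After rescaling $X$, we obtain an open flow box $V=\Delta\times(0,1)$ with $X=\partial_t$ that meets every orbit.

By Lemma \ref{lem:coboundary}, $\omega$ has a primitive $\nu$ such that $h=\nu(X)$ is compactly supported in $V$. Then $\nu-h\,dt=\iota_G\omega$ for a vector field $G$. By adding a multiple of $X$ to $G$, we arrange that $dt(G)=0$ near $\supp h$. Then $\nu(G)=0$ and $\mathcal L_G\nu=\nu-h\,dt$. For small $s$, the flow $G_s$ of $G$ satisfies
$$\tfrac{d}{ds}\big(e^{-s}G_s^*\nu\big)=-e^{-s}(h\circ G_s)\,dt.$$
Fix a small $s>0$. Then $e^{-s}G_s^*\nu=\nu+H\,dt$, with $H$ compactly supported in $V$. Comparing self-linking numbers gives $0=2\int H\,dt\wedge\omega$.

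The characteristics of $\omega+d(H\,dt)$ in $V$ are the graphs of the Hamiltonian isotopy $g_t$ of $H$, and we have just shown that $g_1$ has zero Calabi invariant. Choose $H'$, compactly supported in $V$ and of arbitrarily small $L^1$ norm, whose isotopy $g'_t$ has $g'_1=g_1$. The map $(z,t)\mapsto(g'_tg_t^{-1}z,t)$ extends by the identity to $M$ and carries $\omega+d(H\,dt)$ to $\omega+d(H'dt)$. It is isotopic to the identity, because the compactly supported diffeomorphism group of a disk is contractible \cite{Sm}. By \eqref{eq:linear},
$$\dist(\omega,e^{-s}\omega)=\dist(\omega,\omega+d(H'dt))\leq2\int|H'\,dt\wedge\omega|.$$
So $\dist(\omega,e^{-s}\omega)=0$. By homogeneity, $\dist(\omega,e^{-ks}\omega)=0$ for all $k\geq1$. Finally, $\dist(e^{-ks}\omega,0)\to0$ by \eqref{eq:linear}.
\end{proof}

\subsection{Creating a neck of positive scalar curvature}

Consider a background on the manifold $Y$ of Section \ref{subsec:handles}. Assume that $\Omega$ is self-dual, and that on $Z\#B_+\#B_-$ it is symplectic off the two zero circles. A \textbf{core} is a subset $W\subset\{\chi_*=0\}$ formed from a closed sub-cylinder of $Z$, the two handles, and concentric closed balls in $B_\pm$, such that $N$ contains the complement of its interior.

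\begin{prop}\label{prop:neck}
Suppose that each of $B_\pm$ contains a ball, in the interior of $W$ and away from the handles, on which $\int\Omega\wedge\Omega>|\Lk(\Omega|_{S_0})|$. Then there is a tame family containing the given background, up to the choice of $N$ and $\chi$, with the following properties. Its members agree with the given one, and have $\chi=0$, outside $W$. Its cost is bounded in terms of the data on $W$ alone. If it is sealed, then $n(Y)=0$ for large $r$.
\end{prop}

\begin{proof}
\emph{Step 1: a hypersurface.} Push a thin finger out of $S_0$ and through one of the handles, avoiding the zero circle. Then inflate its tip to fill the given ball. By Stokes' theorem, the self-linking number of the restriction of $\Omega$ changes by the integral of $\Omega\wedge\Omega$ over the region swept out. The two handles give opposite signs. By continuity we obtain a hypersurface $S\cong M$ in the interior of $W$ such that $\Omega|_S$ is nowhere zero and $\Lk(\Omega|_S)=0$. Carry $\Gamma_\pm$ along with the isotopy, so that they miss $S$. The complement of $S$ in $Y$ is connected.

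Fix a collar $V\subset N$ of $\partial W$ in $W$, and a neighborhood $[-3,3]\times M$ of $S$ disjoint from it. All changes will take place in a fixed compact subset of the interior of $W$. Choose $\chi$ equal to $1$ near that set and supported in $W$, and shrink $N$ accordingly. Deform $\fq$ so that it vanishes on that set.

\emph{Step 2: correcting a small error.} Let $(g',\Omega')$ agree with the given metric and form outside $[-3,3]\times M$, with $\Omega'$ closed on $W$ and $\|\Omega'^-\|\leq\epsilon$. Extend $g'|_W$ over $Y$ by a fixed auxiliary metric. Since $b_2(Y)=0$, Hodge theory gives a unique exact form $\Theta$ with $\Theta^-=-\Omega'^-$ on $W$ and $\Theta^-=0$ elsewhere. It depends continuously on the data, and $\|\Theta\|\leq\sqrt2\epsilon$.

On $V$, the metric is fixed and $\Theta$ is harmonic. So on a smaller collar in the interior of $V$, the form $\Theta$ has a primitive that is $O(\epsilon)$ in every $C^k$ norm. Cut off this primitive to pass from $\Omega'+\Theta$ on the inside to $\Omega$ on the outside. If $\epsilon$ is small, depending only on the data on $V$, the resulting closed form $\Omega''$ is non-degenerate in the cutoff region. Make it self-dual there by \eqref{eq:graph}. Fix such an $\epsilon$. The correction does nothing if $\Omega'^-=0$.

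\emph{Step 3: removing the form near $S$.} Pull $\Omega$ back by a path of maps of $[-3,3]\times M$, non-decreasing in the first variable and the identity in the second. Let the path start at the identity, be constant near the boundary, and end with a map that collapses $[-2,2]\times M$ onto $S$. The square of the form stays non-negative.

By Lemma \ref{lem:null}, there is a form $\Psi$ joining $\Omega|_S$ to $0$ with $\int|\Psi\wedge\Psi|<\epsilon^2/4$. Let $h(s)$ equal $0$ near $\pm2$ and $1$ on $[-1,1]$, and be monotone in between. On $[-2,2]\times M$, continue the path with the pullbacks of $\Psi$ under $(s,x)\mapsto(\tau h(s),x)$, for $0\leq\tau\leq1$. Along the whole path, the negative part of the square has integral less than $\epsilon^2/2$. The last form vanishes on $[-1,1]\times M$.

Choose a path of metrics that starts at the given one and ends with a product of positive scalar curvature on $[-1,1]\times M$. Apply Lemma \ref{lem:metric} to obtain $\|\Omega'^-\|\leq\epsilon$ along the path. This changes neither the first metric nor the final product region. Next, lengthen that region to $[-T,T]\times M$, which does not change $\|\Omega'^-\|$. Apply Step 2 to all of these pairs.

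We obtain a path of backgrounds with self-dual $\Omega''$. The norms $\|\Omega''\|$ and $\|\scal_-\|$ are bounded independently of $T$. The primitives $\nu$ can be chosen to agree on $N$, since there they are defined on four components with $b_1=0$. So the path is tame, and its cost is bounded in terms of the data on $W$.

\emph{Step 4: vanishing.} On some unit segment of the neck, $\Omega''$ has $L^2$ norm $O(T^{-1/2})$, and so has a primitive with the same bound. Gradually subtract the differential of a cutoff of this primitive, so that the form vanishes on a smaller segment. Given $r$, this deformation is $r$-admissible for large $T$. Now lengthen the smaller segment indefinitely. We include all of these backgrounds in the family. The bounds of Step 3 persist, uniformly in $r$.

Suppose that the family is sealed and $n(Y)=1$. Then the holonomy map is onto $U(1)^2$ for every length of the last segment; by compactness, this holds for every $\fp$. By Theorem \ref{thm:gluing}(1), it is also onto for the solutions on the limiting manifold with $\cE\leq2e_0$. These solutions are irreducible. By Theorem \ref{thm:gluing}(2), for generic $\fp$ they lie in a manifold of dimension $2-1=1$. This contradicts Sard's theorem.
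\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:almost}}\label{sec:proofs}

We begin with the simpler of the two arguments.

\subsection{Proof of Theorem \ref{thm:almost}}

Suppose that the levels without closed characteristics do not form a null set. Then there are disjoint compact intervals $I_\pm\subset(-1,1)$ in each of which they do not form a null set. In the notation of Example \ref{exe:levels}, fix compatible complex structures on the bundles $\ker\lambda_a$. Extend them to $\Omega$-compatible structures $J_k$ by $J_k\partial_a=kX_a$.

We claim that for each $K$ and all large $k$, no $J_k$-curve with $\int\Omega\leq K$ meets every level of $I_+$, and likewise for $I_-$. Otherwise, take a sequence of such curves. Let $\mu_k$ be the pushforwards of their $\Omega$-area measures under $a$. By Fatou's lemma,
$$\liminf_k\,k\,\mu_k([b-1/k,b+1/k])<\infty$$
for almost every $b$ in the interval. Fix such a $b$, and use $k(a-b)$ as the new coordinate. Then $J_k$ converges to a structure adapted to $(\lambda_b,\omega_b)$. Along a subsequence, the curves have bounded area in $(-1,1)\times M$, and their limit is non-zero with zero $\omega_b$-energy. By Lemma \ref{lem:vertical}, level $b$ has a periodic orbit. This contradicts the choice of the interval and proves the claim.

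Take $Z=[-1,1]\times M$, with its collars beyond $I_\pm$. Attach the handles at two small Darboux balls lying between $I_-$ and $I_+$. Take $B_\pm$ large enough for Proposition \ref{prop:neck}, and choose a core $W$ disjoint from $I_\pm\times M$. Fix the data on $W$. The families in Propositions \ref{prop:handles} and \ref{prop:neck} then have cost at most some $K$, whatever almost-complex structure is used outside $W$. Use one that equals $J_k$ on $I_\pm\times M$, with $k$ large.

Suppose that a curve satisfying \eqref{eq:limit} meets a collar of $Z$. By the claim, it omits a level of the adjacent interval $I_\pm$. Its part beyond that level is then a non-zero compact curve on which $\Omega$ is exact, which is impossible. So both families are sealed, and $1=n(Y)=0$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Suppose that $X$ is minimal. Then it has no zeros, so it is the Hamiltonian vector field of some $(\lambda,\omega)$.

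There is now an extra difficulty. Theorem \ref{thm:barrier} applies to $\omega$, but not to nearby forms, which need not be minimal. Both necks must therefore be modeled on $\omega$ itself, and then Stokes' theorem leaves no symplectic volume between them. We will bring in the missing volume through a handle. During that deformation, the necks are sealed by Lemma \ref{lem:hbar}.

\emph{Step 1: choices.} Rescale $\omega$ and $X$ by constants, and choose $\lambda$ and $J$ so that $J$ is standard on a flow box $B=\{|z|<2,|t|<2\}$. Let $\hbar$ be given by Lemma \ref{lem:hbar}. Let $c_2\geq c_1$ be the universal constant that appears in Step 2. Fix $0<\epsilon<1/8$ with $c_2\epsilon<\pi\hbar$.

Every orbit meets every non-empty open set. Apply Lemma \ref{lem:coboundary} to the function $1$, and bound the remainder $h$ from above by a product. We obtain $f$ with
$$Xf+Hb\geq1,$$
where $H(z)\geq0$ is radial with support in $\{\frac12|z|^2<\epsilon\}$, and $b(t)\geq0$ has support in $(-1,1)$.

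Choose the following functions of $a$, each bounded along with all of its derivatives:
\begin{itemize}
\item $\varphi_0$, with $\varphi_0'>0$ everywhere and $\varphi_0=a$ on $[-2,2]$;
\item $\varphi_*$, with $\varphi_*=a$ on $[-2,2]$, $\varphi_*'>0$ for $3\leq|a|<7$, and $\varphi_*=0$ for $|a|\geq7$;
\item $\varphi_2$, vanishing on $[-6,6]$, with $\varphi_2'>0$ elsewhere;
\item $v$, with $v'\geq0$ supported in $\{2<|a|<3\}$, and $\varphi_*'+v'>0$ on $[-3,3]$.
\end{itemize}
For $0<\eta\leq1$, put $\varphi_1=\varphi_*+\eta\varphi_2$, and for $0\leq\tau\leq1$ put $\varphi_\tau=(1-\tau)\varphi_0+\tau\varphi_1$.

Consider the rectangle $\{|a|<3,|t|<2\}$ in the plane of $w=a+it$, with the point $w=1$ removed. On it choose a one-form $\gamma$ with $d\gamma=v'b\,da\wedge dt$. We require that $\gamma$ vanish near the outer boundary and on $\{|w+1|\leq\frac12\}$, and that $\gamma=k\,d\arg(w-1)$ on $\{0<|w-1|\leq\frac12\}$. This is possible with $2\pi k=-\int v'b\,da\wedge dt$.

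Let $\delta>0$ be small, depending only on the choices so far and not on $\eta$. For $L\geq10$, apply Section \ref{subsec:closing} to
$$Z=[-L-3,L+3]\times M,\qquad\Omega=\omega+\delta\,d(\varphi_0\lambda),$$
with the structure $J_{\delta\varphi_0}$. On $Z$, let $\chi_*$ vanish for $|a|\leq L$ and equal $1$ for $|a|\geq L+1$. Let $\chi_0$ equal $1$ exactly for $|a|\leq L+2$. The radii of $B_\pm$, and then $L$ and $\eta$, will be fixed in Step 5.

On $[-2,2]\times B$ we have $\Omega=dx\wedge dy+\delta\,da\wedge dt$. Use linear coordinates $(z,w)$ on $B_\pm$ in which $\Omega$ has the same expression. Attach the handles at the balls $\{|z|^2/\delta+|w\mp1|^2\leq\frac14\}$ in $Z$, with $S_0=\{0\}\times M$.

\emph{Step 2: widening the handles.} Let $G$ be a diffeomorphism of $[0,\infty)$ with $G(p)=p$ for $p\geq1/2$. Define a radial change of coordinate $z'\mapsto z$ by $\frac12|z|^2=G(\frac12|z'|^2)$. Attach the handles using the coordinates $(z',w\mp1)$ in $Z$ and $(z',w)$ in $B_\pm$. Then $\Omega$ extends over each handle as
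\begin{equation}\label{eq:wide}
d\big(G(p_1)\,d\theta_1+\delta p_2\,d\theta_2\big).
\end{equation}
Its square is $\delta G'(p_1)\,(d\nu_{\varrho_0})^2$, so it is symplectic off the zero circle.

The manifold of Step 1 corresponds to a choice $G_0$ with $G_0(p)=\delta p$ on $[0,\frac14]$. Choose $G_1$ with $G_1(p)=\epsilon+\delta p$ on $[\frac12\varrho_0^2,\frac32\varrho_0^2]$, and interpolate linearly from $G_0$ to $G_1$. Along this path, $\Omega=\delta\,d\nu_{\varrho_0}$ on $U$.

Keep the metric and $\fq$ on $U$ fixed. Elsewhere, use the metric given by a continuous choice of compatible almost-complex structure, unchanged for $|a|\geq3$ and on the outer parts of $B_\pm$, and take $\fq=\kappa^+$. Let $\chi$ be a fixed function, supported in the two copies of $U$ and equal to $1$ near the closure of $U'$.

A handle is simply connected. So, up to an exact form, $\nu$ equals the primitive shown in \eqref{eq:wide}. On $U$ this is $\delta\nu_{\varrho_0}+\tau\epsilon\,d\theta_1$, with $0\leq\tau\leq1$. The cost along the path is therefore at most $c_2(\delta+\epsilon)$, where $c_2$ depends only on the fixed model handle.

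\emph{Step 3: bringing in volume.} Let $\Omega_0$ be the form at the end of Step 2. Extend $p_1,p_2,\theta_1,\theta_2$ from the upper handle, by their defining formulas, to $B_+$ and to the bidisk $\{|z|\leq1,|w-1|\leq\frac12\}$ in $Z$. On this region, regard $H$ as a function of $G_1(p_1)$, in place of $\frac12|z|^2$. It is supported in $\{p_1<\frac12\varrho_0^2\}$. So it vanishes on $U$, and $H\,d\theta_2$ is smooth by \eqref{eq:axis}.

Extend $H\gamma$ over this region as $kHu(p_2)\,d\theta_2$. Here $u=1$ for $p_2\geq-1$, $u=0$ for very negative $p_2$, and $|kHu'|<1$. Extend $H\gamma$ by zero over the rest of $Y$. On $Z\#B_+\#B_-$, define
$$\Omega_\tau=\Omega_0+\tau\delta\,\big(d((\varphi_1-\varphi_0)\lambda)+dv\wedge df+d(H\gamma)\big),\qquad0\leq\tau\leq1.$$
The first two added terms vanish for $|a|\leq2$, and are extended by zero over the handles and $B_\pm$. We check that $\Omega_\tau$ is symplectic off the zero circles.
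\begin{itemize}
\item For $|a|\geq3$, it equals $\omega+\delta\,d(\varphi_\tau\lambda)$, and $\varphi_\tau'>0$.
\item On the lower bidisk, the lower handle and $B_-$, it equals $\Omega_0$.
\item On the upper bidisk, the upper handle and $B_+$, it is given by \eqref{eq:wide} with $p_2$ replaced by $p_2+\tau kHu$. This multiplies the square by $1+\tau kHu'>0$.
\item On the rest of $\{|a|\leq3\}$, it equals $\omega+\delta\Theta_\tau$, where $\Theta_\tau$ does not depend on $\delta$, $L$ or $\eta$. Its square is $2\delta\,\Theta_\tau(\partial_a,X)\,da\wedge\lambda\wedge\omega+O(\delta^2)$, and
$$\Theta_\tau(\partial_a,X)=\varphi_\tau'+\tau v'(Xf+Hb)\geq(1-\tau)\varphi_0'+\tau(\varphi_*'+v')>0.$$
\end{itemize}

Choose metrics as in Step 2, now using $J_{\delta\varphi_\tau}$ for $|a|\geq3$. Extend the data over the rest of $Y$ as in Section \ref{subsec:closing}. The data on $U$, including $\nu$, do not change. So the cost is still at most $c_2(\delta+\epsilon)$.

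\emph{Step 4: the count is one.} For small $\delta$, the family of Proposition \ref{prop:handles} and the compact families of Steps 2 and 3 all have cost less than $2\pi\hbar$. Suppose that a curve satisfying \eqref{eq:limit} meets $\{\chi_*>0\}$. Then on its part in $Z$, the function $a$ has a maximum or a minimum $m$ with $L<|m|<L+2$. In the slab $\{|a-m|<1\}$ we have $\Omega\geq\omega_{\delta\varphi_\tau}$ on complex lines. Also $\delta\varphi_\tau$ is $C^\infty$-small, uniformly in $L$, $\eta$ and $\tau$. This contradicts Lemma \ref{lem:hbar}.

So the three families are sealed. It follows that the background with form $\Omega_1$ has $n(Y)=1$ for large $r$. This holds for every $L$ and $\eta$, and for all sufficiently large $B_\pm$.

\emph{Step 5: the count is zero.} The form $\Omega_1|_{S_0}$ does not depend on $B_\pm$, $L$ or $\eta$. Fix $B_\pm$ and a core $W$, containing the levels $|a|\leq4$ and no others, so that Proposition \ref{prop:neck} applies. The data on $W$ can be chosen independently of $L$ and $\eta$. Hence the proposition gives a family whose cost is at most a constant $K$ independent of $L$ and $\eta$.

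We claim that this family is sealed for some $L$ and $\eta$. If not, then for all $L$ and $\eta$ there is a $J_{\delta\varphi_1}$-curve in one component of $\{4<|a|<L+3\}$, with $\int\Omega_1\leq K$, on which the maximum of $|a|$ lies in $[L,L+2]$. The integral of $\omega_{\delta\varphi_1}$ over it is at most $K$. On $\{4<|a|<6\}$ we have $\varphi_1'=\varphi_*'$, which has a positive lower bound. So the area of the curve there is bounded independently of $L$ and $\eta$.

Fix $L$ and let $\eta\to0$. By Lemma \ref{lem:area} and (C2), we obtain a $J_{\delta\varphi_*}$-curve on which the maximum of $|a|$ lies in $[L,L+2]$. Its area in $\{7<|a|<8\}$ is bounded independently of $L$. But $J_{\delta\varphi_*}=J$ for $|a|\geq7$. Letting $L\to\infty$ contradicts Theorem \ref{thm:barrier} or its version for maxima. This proves the claim.

For such $L$ and $\eta$, Proposition \ref{prop:neck} gives $n(Y)=0$ for large $r$, contrary to Step 4. So $X$ is not minimal. Any invariant probability measure on a non-empty proper closed invariant set has the required property. \qed

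\appendix

\section{Estimates for Jacobians}\label{sec:jacobian}

Part (1) of the next lemma is a local form of a theorem of Parise, Pigati and Stern \cite[Theorem 1.2]{PPS}. We prove both parts by slicing, in the manner of \cite{JS}. We use White's rectifiable slices theorem in the form given in \cite{Je}: a normal $k$-current in Euclidean space is integer rectifiable if, for every orthogonal projection onto a $k$-plane, almost every slice is a finite sum of point masses with integer weights.

\begin{lem}\label{lem:jacobian}
Let $\alpha$ be a smooth section of a Hermitian line bundle over an open cube in $\R^4$. Let $D$ be a unitary connection with real curvature $F$. Define $j$ by \eqref{eq:defs}, and put
$$\fE=\int|D\alpha|^2+r(1-|\alpha|^2)^2+r^{-1}|F|^2.$$
\begin{enumerate}
\item If $r\to\infty$ and $\fE$ stays bounded, then every limit of $j/2\pi$ is locally integer rectifiable.
\item For each compactly supported two-form $\zeta$ there is a constant $c$ such that, for large $r$,
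$$\Big|\int\zeta\wedge j\Big|\leq c\,(r^{-1/4}+\fE^{1/2})\,\fE.$$
\end{enumerate}
\end{lem}

\begin{proof}
Multiply $\alpha$ by a smooth positive function of $|\alpha|$, constant near zero, to obtain a section $\alpha'$ of unit length wherever $|\alpha|\geq1/2$. Define $\fb'$ and $j'$ using $\alpha'$. Then $|\fb-\fb'|\leq c\,|1-|\alpha|^2|\,|D\alpha|$. So $j-j'$ is the differential of a form with $L^1$ norm at most $cr^{-1/2}\fE$, and it suffices to treat $j'$. This form is closed, it is supported in $\{|\alpha|\leq1/2\}$, and it is bounded pointwise by a constant times the integrand of $\fE$.

Write the cube as a product of two squares, with points $(x,y)$. Let $\fE_y$ be the integral of the energy density over the slice through $y$, and suppose that $\fE_y\leq r^{1/4}$. Consider a coordinate line in the slice that meets $\{|\alpha|\leq1/2\}$. Either $|\alpha|\leq3/4$ along the whole line, or $|\alpha|$ passes from $1/2$ to $3/4$. In both cases the line carries energy at least $c^{-1}\sqrt r$. These lines therefore form a set of measure at most $cr^{-1/4}$.

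So the slice has a rectangular grid of mesh $O(r^{-1/4})$ on which $|\alpha'|=1$. The integral of $j'$ over a cell is $2\pi$ times the winding number of $\alpha'$ around its boundary. For a test function $h$, let $G(y)$ be the integral of $hj'$ over the slice. Choosing a point $x_l$ in each cell, we get integers $d_l$ with
\begin{equation}\label{eq:slice}
\Big|G(y)-2\pi\sum_ld_l\,h(x_l,y)\Big|\leq c\,r^{-1/4}\|h\|_{C^1}\fE_y,\qquad\sum_l|d_l|\leq c\,\fE_y.
\end{equation}
Since $j'$ is closed, integration by parts in $x$ also gives
\begin{equation}\label{eq:bv}
\|G\|_{W^{1,1}}\leq c\,\|h\|_{C^1}\fE.
\end{equation}

To prove (1), note that by \eqref{eq:bv} the functions $G$ converge in $L^1$ to the slices of the limit, evaluated on $h$. Pass to a subsequence so that they converge almost everywhere for a countable dense set of $h$. By Fatou's lemma, for almost every $y$ the energies $\fE_y$ are bounded along a further subsequence. By \eqref{eq:slice}, the slice of the limit of $j'/2\pi$ at $y$ is then a finite sum of point masses with integer weights. The same argument applies in small rotated cubes. Now apply the slices theorem to the restriction of the limit to a ball of generic radius.

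To prove (2), it suffices to take $\zeta=h\,dy_1\wedge dy_2$, so that $\int\zeta\wedge j'=\int G$. There is $c'>0$ such that all the $d_l$ vanish when $\fE_y<c'$. By \eqref{eq:slice}, these $y$ contribute at most $cr^{-1/4}\fE$. The remaining $y$ form a set of measure at most $\fE/c'$. By \eqref{eq:bv} and the Sobolev inequality in the plane, $\|G\|_{L^2}\leq c\,\fE$. So they contribute at most $c\,\fE^{3/2}$.
\end{proof}

\end{document}
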